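# Smooth collapsing of the Kähler–Ricci flow and K-semistability

Claude

*Autonomous unpublished manuscript*

**Abstract.** Suppose that a Kähler–Ricci flow on a compact Kähler manifold collapses a Fano fibration in finite time. We prove that the flow converges smoothly near a smooth fibre if and only if that fibre is K-semistable. In that case the limit is the pullback of a smooth Kähler metric on the base, and the rate of convergence is $(T-t)^{1-\varepsilon}$ in every $C^N$ norm. No symmetry, local triviality or projectivity is assumed.

## 1. Introduction

Let $X$ be a compact Kähler manifold of dimension $n$. Let $\omega(t)$, $0\le t<T<\infty$, be a maximal solution of
$$\partial_t\omega=-\operatorname{Ric}(\omega),\qquad \omega(0)=\omega_0 .$$
Let $\Phi:X\to Y$ be a holomorphic surjection with connected fibres onto a normal Kähler space $(Y,\omega_Y)$ such that
$$[\omega_0]-2\pi Tc_1(X)=\Phi^*[\omega_Y].$$
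Such a map always exists, by a theorem of Hacon and Xie (see [JS4, §1]). We consider the collapsing case, in which $k=\dim Y$ and $m=n-k$ are both positive. Let $Y^\circ$ be the set of smooth points of $Y$ that are regular values of $\Phi$. The fibres $X_y$, $y\in Y^\circ$, are Fano manifolds.

The analytic minimal model program of Song and Tian [ST] predicts that over $Y^\circ$ the flow converges, in a suitable sense, to the pullback of a Kähler metric. This formulation is taken from the introduction of Tosatti–Zhang [TZ]. For the blow-up of $\mathbb P^2$ the question goes back to Feldman–Ilmanen–Knopf [FIK]. Smooth convergence in the analogous infinite-time problem was proved by Hein–Lee–Tosatti [HLT].

### Previous results

- Song–Weinkove [SW] treated symmetric metrics on Hirzebruch surfaces. Song–Székelyhidi–Weinkove [SSW] proved $\omega(t)\le C\omega_0$ and subsequential Gromov–Hausdorff convergence on projective bundles. Fu–Zhang [FZ] treated further Fano bundles.
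- For Zariski locally trivial Fano bundles, Jian–Song [JS1, JS2] proved that tangent flows split and that the limiting potential on the base is $C^{1,1}$. For Kähler–Einstein fibres they also proved a Type I curvature bound.
- On surfaces, the Type I curvature bound was proved by Cifarelli–Conlon–Hallgren–Zhang [CCHZ] and Xu–Zhang [XZ].
- In full generality, Jian–Song [JS3, JS4] proved Type I bounds for the scalar curvature and the fibre diameters, a Hölder bound for the potential, and Gromov–Hausdorff convergence to a metric space homeomorphic to $Y$.

Type I curvature bounds control derivatives only after rescaling. As far as I know, for general initial metrics neither smoothness of the limit nor smooth convergence was known, even on a ruled surface.

### Results

Let $Y^{ss}\subset Y^\circ$ be the set of points with K-semistable fibre. It is open, by [BLX] applied to the Hilbert scheme. All $C^N$ norms below are taken with respect to the fixed metric $\omega_0$.

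**Theorem 1.1.** *For $y\in Y^\circ$ the following are equivalent.*

*(a) $X_y$ is K-semistable.*

*(b) $\omega(t)$ converges in $C^\infty$ on a neighbourhood of $X_y$ as $t\to T$.*

*(c) On some neighbourhood of $X_y$, $\omega(t)$ is bounded in $C^N$ for every $N$.*

*Moreover, there is a smooth Kähler metric $\omega_T$ on $Y^{ss}$ such that, for every compact $K\subset Y^{ss}$, every $N$ and every $\varepsilon>0$,*
$$\|\omega(t)-\Phi^*\omega_T\|_{C^N(\Phi^{-1}K)}\le C_{K,N,\varepsilon}(T-t)^{1-\varepsilon}.\tag{1.1}$$

No exponent greater than $1$ is possible, since the fibre class is $2\pi(T-t)c_1(X_y)$.

**Corollary 1.2.** *If $m=1$, in particular on surfaces, the flow converges smoothly over all of $Y^\circ$. If $Y^{ss}=Y$, for example on any projective bundle, then $\omega(t)\to\Phi^*\omega_T$ in $C^\infty(X)$, and $(X,\omega(t))$ converges in the Gromov–Hausdorff sense to the smooth Kähler manifold $(Y,\omega_T)$.*

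Theorem 1.1 also shows that smooth convergence fails near every K-unstable smooth fibre, for every initial metric. I make no claim about weaker convergence there, or about singular fibres.

### Method

The main idea comes from Chen–Hallgren–Lavoyer [CHL], who study noncollapsed singularities modelled on asymptotically conical shrinkers, building on [CS]. They observe that the modes of the drift Laplacian below the critical eigenvalue are pluriharmonic and can be subtracted. Hypercontractivity prevents mass from escaping to infinity, so the resulting decay can be iterated.

We apply this idea to the heat equation satisfied by each derivative of the potential. The modes to subtract are the linear functions on the base. This gives a Schauder-type estimate (Theorem 6.1), which can be applied to derivatives of all orders.

The spectral gap needed for this holds when the entropy takes its largest possible value (§3). We show in §4 that K-semistability forces this value, by counting holomorphic sections. That step is inspired by the relation between entropy and degenerations in [DS, SZ].

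## 2. Conventions and quoted results

Rescale so that $T=1$, and put $\tau=1-t$. We omit $\Phi^*$ and write
$$dd^c=\sqrt{-1}\partial\bar\partial,\qquad \Delta=\operatorname{tr}_\omega dd^c,\qquad \Box=\partial_t-\Delta,\qquad R=\operatorname{tr}_\omega\operatorname{Ric}(\omega).$$
Gradients and norms are Riemannian, $dg=\omega^n/n!$, and $\Delta$ is half the Riemannian Laplacian. Bochner's formula reads
$$\Box|\nabla u|^2=-|\nabla^2u|^2+2\langle\nabla u,\nabla\Box u\rangle,\qquad\text{so}\qquad \Box|\nabla u|\le|\nabla\Box u|.\tag{2.1}$$

Put $\hat\omega=\tau\omega_0+t\omega_Y$, and fix a volume form $\Omega$ with $\operatorname{Ric}(\Omega)=\omega_0-\omega_Y$. Then $\omega=\hat\omega+dd^c\varphi$, where $\dot\varphi=\log(\omega^n/\Omega)$ and $\varphi(0)=0$. The maximum principle and the Schwarz lemma give the standard bounds (see [TZ] or [JS4, §2])
$$|\varphi|\le C,\qquad \dot\varphi\le C,\qquad \omega\ge C^{-1}\omega_Y,\qquad \Box\dot\varphi=\operatorname{tr}_\omega(\omega_Y-\omega_0)\le C.\tag{2.2}$$
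In particular, smooth cutoff functions on the base have bounded gradient and Laplacian. A smooth fibre has volume $(2\pi\tau)^mV$, where $V=c_1(X_y)^m/m!$. Set
$$\mathcal N_*=\log V-m .$$

We use coordinates $z$ defined near a closed ball $\bar B_4\subset Y^\circ$, and write $X(r)=\Phi^{-1}(B_r)$. Fix a cutoff $0\le\chi(z)\le1$ that equals $1$ on $B_3$ and is supported in $B_4$.

### Heat kernels

For a base point $(x_0,t_0)$, put $\tau_0=1-t_0$ and $\theta=t_0-t$. The conjugate heat kernel and the Nash entropy are
$$\nu_\theta=\nu_{x_0,t_0;t}=(2\pi\theta)^{-n}e^{-f}dg_t,\qquad \mathcal N(\theta)=\mathcal N_{x_0,t_0}(\theta)=\int f\,d\nu_\theta-n .$$
We write $\|\cdot\|_{q,\theta}$ for the $L^q(\nu_\theta)$ norm. We often use $\frac{d}{d\theta}\int u\,d\nu_\theta=-\int\Box u\,d\nu_\theta$. The following facts hold with constants independent of the base point.

**(H1)** [B1, §§5, 7]. $\mathcal N$ is nonincreasing, $-C\le\mathcal N\le0$, $f\ge-C$, and $\int f^2d\nu_\theta\le C$.

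**(H2)** [P, §9]. The function $P=\theta(2\Delta f-\frac12|\nabla f|^2+R)+f-2n$ satisfies $P\le0$. Also $\Box(\theta f)=-n-P$.

**(H3)** [HN], [B1, Theorem 12.1]. We have $\operatorname{Var}_{\nu_\theta}(u)\le\theta\int|\nabla u|^2d\nu_\theta$. The heat flow is a contraction from $L^2(\nu_{\theta'})$ to $L^3(\nu_\theta)$ if $\theta'\ge2\theta$. By Duhamel's formula, if $u,h\ge0$ and $\Box u\le h$, then
$$\|u\|_{3,\theta}\le\|u\|_{2,e\theta}+\int_\theta^{e\theta}\|h\|_{3,\theta'}\,d\theta' .$$

**(H4)** [B1, Corollary 5.11]. For $t<t_0<t_1$,
$$\mathcal N_{x_0,t_0}(t_0-t)\le\mathcal N_{x_1,t_1}(t_1-t)+\frac{C}{\sqrt{t_0-t}}\int d_{t_0}(x_0,\cdot)\,d\nu_{x_1,t_1;t_0}+n\log\frac{t_1-t}{t_0-t}.$$

**(H5)** [B1, §10]. For each $\varepsilon>0$ there is $\delta>0$ with the following property. If $|\mathrm{Rm}|\le r^{-2}$ on the backward parabolic neighbourhood of $(x,t)$ of radius $r$, then $\mathcal N_{x,t}(\delta r^2)\ge-\varepsilon$.

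Call a scale $\theta$ **$\delta$-pinched** if $\theta\le\delta^2$ and $\mathcal N(\delta\theta)-\mathcal N(\theta/\delta)\le\delta$.

**(H6)** [B2], [B3, Theorems 2.5, 2.18]; see [HZ, §§2.2–2.3] for the Kähler case. Let $\theta_i$ be $\delta_i$-pinched scales for base points $(x_i,t_i)$, with $t_i\ge\frac12$ and $\delta_i\to0$. Rescale the flows so that $\theta_i$ becomes $1$. Along a subsequence, $\mathcal N_{x_i,t_i}(\theta_i)\to W$, and there is a possibly incomplete Kähler manifold $(\mathcal R,g,J)$, with a probability measure $\nu=(2\pi)^{-n}e^{-f}dg$, such that:

- Via embeddings of an exhaustion of $\mathcal R$, the metrics, complex structures and functions $f$ converge smoothly. The convergence holds on a spacetime neighbourhood of each compact set.
- On $\mathcal R$ we have $\operatorname{Ric}+\nabla^2f=g$ and $P\equiv W$. By (H1), also $\int f\,d\nu=W+n$.
- There are compactly supported cutoffs $0\le\rho_j\le1$ with $\rho_j\to1$ and $\int|\nabla\rho_j|^2d\nu\to0$.

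The last property is the usual consequence of the singular set having Minkowski codimension at least four.

**(H7)** [JS4, Theorem 1.1(ii) and Lemma 4.1], which rest on [JS3]. Every fibre has diameter at most $C\sqrt\tau$ in $(X,d_t)$. For $t_0<t_1$,
$$\int d_{t_0}(x_1,\cdot)^2\,d\nu_{x_1,t_1;t_0}\le C(t_1-t_0).$$
These recent results are used only in Lemma 3.3.

We also need a tail bound. Let $U\subset B_4$ be a neighbourhood of a compact set $K$, and suppose $\Phi(x_0)\in K$. Then
$$\nu_\theta(X\setminus\Phi^{-1}U)\le C_{K,U}\,e^{-1/\sqrt\theta}.\tag{2.3}$$
To see this, take a smooth function $\rho$ on the base that equals $0$ on $K$ and $1$ outside $U$. For constant $\lambda\ge1$ we have $|\Delta e^{\lambda\rho}|\le C\lambda^2e^{\lambda\rho}$. Hence $\int e^{\lambda\rho}d\nu_\theta\le e^{C\lambda^2\theta}$. Now take $\lambda=\theta^{-1/2}$.

From now on $x_0\in X(1)$, $t_0$ is close to $1$, and $\theta\le e^{-1}$.

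## 3. Maximal entropy and a spectral gap

Let $\ell$ be a real linear function of $z$, and let $|\ell|$ denote the norm of its coefficient vector. Then $\Box\ell=0$ and $|\nabla\ell|\le C|\ell|$. By (2.1),
$$\Box(\chi^2|\nabla\ell|^2)\le-\tfrac12\chi^2|\nabla^2\ell|^2+C|\ell|^2 .$$
So for a large fixed $C_1$, the bounded quadratic forms
$$M_\theta(\ell)=\int\chi^2|\nabla\ell|^2d\nu_\theta+C_1\theta|\ell|^2$$
satisfy
$$\partial_\theta M_\theta(\ell)\ge\tfrac12\int\chi^2|\nabla^2\ell|^2d\nu_\theta+|\ell|^2 .\tag{3.1}$$
Call $\theta$ **$\delta$-good** if it is $\delta$-pinched and
$$\theta\ge\tau_0/\delta,\qquad \theta\,\partial_\theta M_\theta\le\delta M_\theta,\qquad M_{e\theta}\le2M_\theta .$$

**Lemma 3.1.** *The set of $s\in[1,\log\frac1{\tau_0}]$ for which $e^{-s}$ is not $\delta$-good has measure at most $C_\delta(1+|\log\det M_{\tau_0}|)$.*

*Proof.* Since $\mathcal N$ is monotone and bounded, pinching fails on a set of measure at most $C_\delta$. The same is true of the condition $\theta\ge\tau_0/\delta$.

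The function $\log\det M_{e^{-s}}$ is decreasing and bounded above. Where the second displayed condition fails, its derivative is below $-\delta$. Where the third fails, it drops by at least $\log2$ on $[s-1,s]$. ∎

**Lemma 3.2.** *In (H6), suppose that the scales $\theta_i$ are $\delta_i$-good. Then there is a map $\zeta:\mathcal R\to\mathbb R^{2k}$ whose gradients $\nabla\zeta^a$ are parallel, orthonormal, and span a $J$-invariant subbundle. Moreover $W\le\mathcal N_*$. If equality holds, then $f-|\zeta|^2/2$ is constant.*

*Proof.* Let $\ell_i^a$ be an $M_{\theta_i}$-orthonormal basis, and set
$$\zeta_i^a=\theta_i^{-1/2}\Big(\chi\ell_i^a-\int\chi\ell_i^a\,d\nu_{\theta_i}\Big).$$
If $M_{\theta_i}(\ell)=1$, then (3.1) and goodness give
$$\tfrac12\theta_i\int\chi^2|\nabla^2\ell|^2d\nu_{\theta_i}+\theta_i|\ell|^2\le\delta_i .$$
By the Poincaré inequality (H3), $\|\chi|\nabla\ell|-1\|_{2,\theta_i}\to0$. By (2.3), $\|\nabla(\chi\ell)\|_{2,\theta_i}\to1$. A second use of (H3) gives $\int(\zeta_i^a)^2d\nu_{\theta_i}\le1+o(1)$.

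Every small ball in $\mathcal R$ has positive mass, so by (2.3) its image meets $X(2)$ for large $i$. By (2.2) the image then lies in $X(3)$, where the $\zeta_i^a$ are harmonic. A subsequence therefore converges smoothly to a map $\zeta$ with parallel orthonormal gradients and $\int|\zeta|^2d\nu\le2k$. The span of the gradients is $J$-invariant because the fibres are complex submanifolds.

The level sets of $\zeta_i$ in $X(3)$ are fibres. Their rescaled volumes tend to $(2\pi)^mV$, because $(1-t_i)/\theta_i\to0$. The coarea formula, applied over compact subsets of $\mathcal R$, gives
$$\int_{\mathcal R}e^{-|\zeta|^2/2}dg\le(2\pi)^nV .$$
By Jensen's inequality,
$$W+n-k\le\int\Big(f-\frac{|\zeta|^2}2\Big)d\nu\le\log\int e^{f-|\zeta|^2/2}d\nu\le\log V .$$
This proves the inequality and its equality case. ∎

**Lemma 3.3.** *If $\Lambda\ge1$ and $\Lambda\tau_0\le e^{-1}$, then $\mathcal N_{x_0,t_0}(\Lambda\tau_0)\le\mathcal N_*+C\Lambda^{-1/2}$.*

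*Proof.* By (H7) and continuity, there is a ball $U\subset B_1$ around $\Phi(x_0)$ such that $d_{t_0}(x_0,\cdot)\le C\sqrt{\tau_0}$ on $\Phi^{-1}U$.

At time $t$, the integral over $\Phi^{-1}U$ of the Jacobian of $z$ equals $(2\pi\tau)^mV|U|$. The volume of $X$ is $\int\hat\omega^n/n!\le C\tau^m$. Hence there are $t_i\to1$ and $x_i\in\Phi^{-1}U$ at which this Jacobian is bounded below independently of $i$.

For these base points, $M_\theta(\ell)\ge|\nabla\ell|^2(x_i,t_i)$. So $|\log\det M_\theta|$ is bounded independently of $i$ and $\theta$. By Lemma 3.1 there are $\delta_i$-good scales $\theta_i$ with $\delta_i\to0$.

Put $t=t_0-\Lambda\tau_0$. Lemma 3.2 and monotonicity give $\limsup_i\mathcal N_{x_i,t_i}(t_i-t)\le\mathcal N_*$. Now apply (H4). By (H7), its error terms are at most $C\Lambda^{-1/2}+n\log(1+\Lambda^{-1})$. ∎

**Lemma 3.4 (spectral gap).** *For every $\eta>0$ there is $\delta>0$ with the following property. Suppose that $\theta$ is $\delta$-good and $\mathcal N(\theta)\ge\mathcal N_*-\delta$. If a smooth vector field $Z$ is $L^2(\nu_\theta)$-orthogonal to $\nabla(\chi\ell)$ for every linear $\ell$, then*
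$$\|Z\|_{2,\theta}^2\le\theta\|\nabla Z\|_{2,\theta}^2+\eta\|Z\|_{3,\theta}^2 .$$

*Proof.* Otherwise, take counterexamples $Z_i$ with $\delta_i\to0$. Rescale so that $\theta_i=1$, and normalize $\|Z_i\|_3=1$. Lemma 3.2 applies with $W=\mathcal N_*$.

A subsequence of $Z_i$ converges to a field $Z$ on $\mathcal R$, weakly in $W^{1,2}_{\rm loc}$ and strongly in $L^2_{\rm loc}$. The $L^3$ bound prevents loss of $L^2$ mass. Therefore
$$\int|Z|^2d\nu\ge\int|\nabla Z|^2d\nu+\eta,\qquad \int\langle Z,\nabla\zeta^a\rangle\,d\nu=0 .\tag{3.2}$$
Write $Z=\sum_a Z_a\nabla\zeta^a+Z'$, with $Z'$ tangent to the level sets of $\zeta$. The decomposition is parallel, so $|\nabla Z|^2=\sum_a|\nabla Z_a|^2+|\nabla Z'|^2$. By truncation and the cutoffs in (H6), both $Z_a$ and $Z'$ can be approximated in $W^{1,2}(\nu)$ by smooth compactly supported objects of the same kind.

The Poincaré inequality passes to the limit for compactly supported functions, and hence holds for $Z_a$. Since $Z_a$ has mean zero, $\int Z_a^2\,d\nu\le\int|\nabla Z_a|^2d\nu$.

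Locally, $\mathcal R$ is the product of a level set of $\zeta$ and a flat factor. Since $f-|\zeta|^2/2$ is constant, each level set is Kähler–Einstein with $\operatorname{Ric}=g$, and $f$ is constant on it. For a compactly supported vector field on a Kähler manifold, the Bochner–Yano formula is
$$\int\big(|\nabla Z'|^2-\operatorname{Ric}(Z',Z')\big)=\tfrac12\int|\mathcal L_{Z'}J|^2\ge0 .$$
Apply it on each level set and integrate in $\zeta$. This gives $\int|Z'|^2d\nu\le\int|\nabla Z'|^2d\nu$. Adding the inequalities for $Z_a$ and $Z'$ contradicts (3.2). ∎

## 4. K-semistability forces maximal entropy

In this section the fibre $F=\{z=0\}$ is K-semistable. We prove the following.

**Proposition 4.1.** *Suppose $t_i\to1$ and $z(x_i)\to0$. Put $\tau_i=1-t_i$ and $S_i=\log(1/\tau_i)$. Then*
$$\frac1{S_i}\int_1^{S_i}|\mathcal N_{x_i,t_i}(e^{-s})-\mathcal N_*|\,ds\to0,\qquad \limsup_{i\to\infty}\frac{\dot\varphi(x_i,t_i)}{S_i}\le-m .$$

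### 4.1. An integrability estimate

All sections below are holomorphic sections of $-pK_X$ near $\overline{X(4)}$. Put
$$\|\sigma\|^2=\int_{X(4)}|\sigma|_\Omega^2\,\Omega,\qquad |\sigma|_\omega^2=e^{p\dot\varphi}|\sigma|^2_\Omega .$$
We write $o_p(1)$ for a quantity that tends to zero as $p\to\infty$.

By Kodaira vanishing, base change and Cartan's theorems, there is a space $L_p$ of sections that restricts isomorphically onto $H^0(F,-pK_F)$. Its dimension is $N_p=Vp^m(1+o_p(1))$. Let
$$E_{p,q}=\bigoplus_{|I|\le q}z^IL_p .$$
Define weights
$$c(q)=\frac{e^{-q/p}}{N_p\sum_{|I|\le p^2}e^{-|I|/p}}\quad(0\le q\le p^2),\qquad c(p^2+1)=0,\qquad b_q=c(q)-c(q+1).$$
Let $c_1\ge c_2\ge\cdots$ list the numbers $c(|I|)$ for $|I|\le p^2$, each repeated $N_p$ times, followed by zeros. Then $\sum_jc_j=\sum_qb_q\dim E_{p,q}=1$. Summing geometric series gives
$$c_1=\frac{1+o_p(1)}{Vp^n},\qquad -\sum_jc_j\log c_j=\log(Vp^n)+k+o_p(1).\tag{4.1}$$
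Similarly, $\bar c:=\frac{N_p}p\sum_{|I|\le p^2}c(|I|)I_1=1+o_p(1)$.

**Lemma 4.2.** *There are $\alpha\in(0,1]$ and $\gamma_p\in(0,1]$, with $\gamma_p\to1$, such that for each large $p$ the following hold for some neighbourhood $U\subset B_2$ of $0$ and some constant $C_p$.*

*(a) For any orthonormal bases $\mathbf e_q$ of $E_{p,q}$, $0\le q\le p^2$, the function*
$$\Theta=\frac1p\sum_qb_q\sum_{\sigma\in\mathbf e_q}\log|\sigma|_\Omega^2$$
*satisfies $\int_{\Phi^{-1}U}e^{-\gamma_p\Theta}\,\Omega\le C_p$.*

*(b) Every unit vector $\sigma\in E_{p,p}$ satisfies $\int_{\Phi^{-1}U}|\sigma|_\Omega^{-2\alpha/p}\,\Omega\le C_p$.*

*Proof.* We use two known results.

First, let $\delta_p(F)$ be the infimum of the log canonical thresholds of the divisors $\frac1{pN_p}\sum_j\operatorname{div}\sigma_j$, over all bases $(\sigma_j)$ of $H^0(F,-pK_F)$. K-semistability implies $\lim_p\delta_p(F)\ge1$ [FO, BJ].

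Second, the exponent $\operatorname{lct}_o(\Theta)=\sup\{\gamma:e^{-\gamma\Theta}\text{ is integrable near }o\}$ is lower semicontinuous under $L^1_{\rm loc}$ convergence of plurisubharmonic functions. For $\gamma$ below the exponent of the limit, the functions $e^{-\gamma\Theta}$ converge in $L^1$ near $o$ [DK, Theorem 0.2].

The fibre $F$ and the set of orthonormal bases are compact. So, as in [RTZ], it suffices for (a) to prove
$$\operatorname{lct}_o(\Theta)\ge\min\{1/\bar c,\ \delta_p(F)\}\qquad\text{for all }o\in F.\tag{4.2}$$
We prove this for arbitrary bases, using the compatible-basis idea of Abban–Zhuang [AZ].

Choose positive integers $d_1,\dots,d_k$ such that $I\mapsto d\cdot I$ is injective on $\{|I|\le p^2\}$. The *leading term* of $\sigma=\sum z^I\sigma_I$, with $\sigma_I\in L_p$, is its nonzero term with least $d\cdot I$. This defines a filtration of $E_{p,q}$. Take coordinates $(z,w)$ at $o$ and trivialize $K_X$ there. If $I$ is the leading index, then
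$$r^{-d\cdot I}\sigma(r^{d_1}z_1,\dots,r^{d_k}z_k,w)\to z^I\sigma_I(0,w)\qquad(r\to0).$$

Suppose first that each $\mathbf e_q$ is compatible with this filtration. Under these rescalings, and up to constants and smooth terms, $\Theta$ tends to
$$\bar c\sum_a\log|z_a|^2+\Theta_F(w).$$
Here $\Theta_F$ is a convex combination of potentials of the divisors that define $\delta_p(F)$. The rescalings preserve $\operatorname{lct}_o$. So (4.2) follows from Hölder's inequality, Fubini's theorem and semicontinuity.

For arbitrary bases, let $\Gamma$ be a prime divisor on a log resolution that computes $\operatorname{lct}_o(\Theta)$. Any two filtrations of a vector space admit a common compatible basis. Choose bases of the $E_{p,q}$ compatible with both $\operatorname{ord}_\Gamma$ and the filtration above, and let $\Theta'$ be the resulting function. A basis compatible with $\operatorname{ord}_\Gamma$ maximizes the sum of the vanishing orders. Hence $\operatorname{ord}_\Gamma\Theta\le\operatorname{ord}_\Gamma\Theta'$, and so $\operatorname{lct}_o(\Theta)\ge\operatorname{lct}_o(\Theta')$. This proves (4.2).

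For (b), the same rescaling gives $\operatorname{lct}_o(\frac1p\log|\sigma|^2_\Omega)\ge\min\{1,\alpha(F)\}$, where $\alpha(F)>0$ is Tian's invariant. Take $\alpha$ to be half of this number. ∎

### 4.2. Weighted norms of sections

Fix $p\ge2$ and a finite-dimensional space $E$ of sections. Define Hermitian forms on $E$ by
$$H_\theta(\sigma)=\int_{X(4)}|\sigma|_\omega^2\,e^{-(p-1)f}\,d\nu_\theta .$$
Let $U\subset B_2$ be open, with $\nu_\theta(\Phi^{-1}U)\ge\frac12$. Let $\mu$ be the normalized restriction of $\nu_\theta$ to $\Phi^{-1}U$, and put $A=-\int\dot\varphi\,d\mu\ge-C$. By (H1),
$$\int\log\frac{d\mu}{\Omega}\,d\mu=n\log\tfrac1\theta-A+O(1).$$
Jensen's inequality therefore gives, for any function $\Theta$ and any $\gamma>0$,
$$\log H_\theta(\sigma)\ge-pA+\int\log|\sigma|_\Omega^2\,d\mu-Cp,\tag{4.3}$$
$$-\gamma\int\Theta\,d\mu\le n\log\tfrac1\theta-A+\log\int_{\Phi^{-1}U}e^{-\gamma\Theta}\Omega+C.\tag{4.4}$$

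By [DK], a small negative power of $|\sigma|_\Omega$ has bounded integral over $X(2)$, uniformly on the unit sphere of $E$. So (4.3) and (4.4) give the first inequality in
$$\theta^{C_E}\|\sigma\|^2\le H_\theta(\sigma)\le C_E\|\sigma\|^2\qquad(\theta\text{ small}).\tag{4.5}$$
The second follows from (2.2) and (H1).

**Lemma 4.3.** *Put $\theta'=(1-\frac1p)\theta$. There is $\theta_E>0$, independent of the base point, such that for $\theta\le\theta_E$,*
$$\operatorname{tr}(H_\theta^{-1}H_{\theta'})\le Cp^n .$$
*Moreover, for every $\varepsilon>0$ there is $\delta>0$, independent of $p$ and $E$, such that if in addition $p\ge1/\delta$ and $\theta$ is $\delta$-pinched, then*
$$\operatorname{tr}(H_\theta^{-1}H_{\theta'})\le p^ne^{\mathcal N(\theta)+\varepsilon}.$$

*Proof.* Let $t=t_0-\theta$ and $t'=t+\theta/p$. For $x\in X$ put
$$\nu'=\nu_{x,t';t},\qquad \mathcal N'(x)=\mathcal N_{x,t'}(\theta/p),\qquad \bar P(x)=\frac p\theta\int_t^{t'}\!\!\int P\,d\nu_{x,t';t''}\,dt''\le0 .$$
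Here $f$ and $P$ still refer to the base point $(x_0,t_0)$. Integrating the identity in (H2) gives
$$(p-1)f(x,t')=p\int f\,d\nu'-n-\bar P(x).\tag{4.6}$$

Normalize $\sigma\in E$ by $\sup_{X(4)\times[0,1)}|\sigma|_\omega=1$. Away from the zeros of $\sigma$ we have $\Box\log|\sigma|^2_\omega=0$. With the constant $\lambda=\theta^{-1/2}$, set
$$\Psi=\max\{\log|\sigma|_\omega^2-\lambda(1-\chi),\,-\lambda\}.$$
This function extends by $-\lambda$ to all of $X$, and $\Box\Psi\le C\lambda$ weakly. Thus for $x\in X(3)$,
$$\log|\sigma|_\omega^2(x,t')\le\int\Psi\,d\nu'+C\sqrt\theta .\tag{4.7}$$
By Jensen's inequality and the definition of $\mathcal N'$,
$$\int(\Psi-pf)\,d\nu'+n+\mathcal N'(x)\le\log\Big(p^n(2\pi\theta)^{-n}\int e^{\Psi-pf}dg_t\Big)\le\log\Big(p^n\big(H_\theta(\sigma)+C^pe^{-\lambda}\big)\Big).$$
By (4.5), the term $C^pe^{-\lambda}$ is negligible for small $\theta$. Combining this with (4.6) and (4.7), we get for $\theta\le\theta_E$
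$$\big(|\sigma|_\omega^2e^{-(p-1)f}\big)(x,t')\le(1+\tfrac1p)\,p^n\,e^{\bar P(x)-\mathcal N'(x)}H_\theta(\sigma).$$

For an $H_\theta$-orthonormal basis $(\sigma_j)$, the sum $\sum_j|\sigma_j(x)|^2$ equals the supremum of $|\sigma(x)|^2$ over the $H_\theta$-unit sphere. Integrate the resulting bound against $\nu_{\theta'}$. The contribution of $X(4)\setminus X(3)$ to the trace is negligible, by (2.3) and (4.5). After decreasing $\theta_E$,
$$\operatorname{tr}(H_\theta^{-1}H_{\theta'})\le(1+\tfrac1p)\,p^n\,\mathcal I+1,\qquad \mathcal I=\int e^{\bar P-\mathcal N'}d\nu_{\theta'} .$$
The integrand of $\mathcal I$ is bounded, by (H1) and (H2). This proves the first claim.

For the second claim, consider any sequence of $\delta_i$-pinched scales with $\delta_i\to0$ and $p_i\to\infty$, and apply (H6). It suffices to show $\limsup\mathcal I\le e^W$.

On compact subsets of $\mathcal R$ we have $\mathcal N'\to0$, by (H5). For $x$ in such a set, the measures $\nu_{x,t';t''}$ concentrate near $x$, as one sees by testing against a cutoff function. Since $P\le0$ everywhere and $P\to W$ locally, we get $\limsup\bar P\le W$ uniformly on compact sets. These sets carry almost all the mass, and the integrand is bounded. Hence $\limsup\mathcal I\le e^W$. ∎

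### 4.3. Proof of Proposition 4.1

We may pass to subsequences. So assume that
$$\bar{\mathcal N}=\lim_i\frac1{S_i}\int_1^{S_i}\mathcal N_{x_i,t_i}(e^{-s})\,ds$$
exists. By Lemma 3.3, $\int_1^{S_i}(\mathcal N-\mathcal N_*)_+\,ds\le C$. Thus $\bar{\mathcal N}\le\mathcal N_*$, and the first assertion is equivalent to $\bar{\mathcal N}\ge\mathcal N_*$.

Fix a large $p$ and any finite-dimensional $E\supset E_{p,p^2}$. Consider the scales $\tau_i(1-\frac1p)^{-l}$ for $0\le l\le l_i$, where $l_i$ is the largest index for which the scale is at most $\theta_E$. Then $\lim_i l_i/S_i=p(1+o_p(1))$.

Write the eigenvalues of $H_{\tau_i}$ relative to $\|\cdot\|^2$, in decreasing order, as $e^{-l_i\lambda_{j,i}}$. By (4.5) we may assume $\lambda_{j,i}\to\lambda_j$ as $i\to\infty$. Set
$$\mathcal Z=\sum_je^{-\lambda_j},\qquad \varrho_j=e^{-\lambda_j}/\mathcal Z .$$

*Step 1: an upper bound for $\mathcal Z$.* For positive Hermitian forms $H,H'$, let $\mathcal F(H,H')=\sum_j\varrho_j\log a_j$, where $a_1\ge a_2\ge\cdots$ are the eigenvalues of $H^{-1}H'$.

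The product $a_1\cdots a_r$ is a squared operator norm on $\Lambda^rE$, and the $\varrho_j$ are nonincreasing. Therefore $\mathcal F(H,H'')\le\mathcal F(H,H')+\mathcal F(H',H'')$. Concavity of the logarithm gives
$$\mathcal F(H,H')-\sum_j\varrho_j\log\varrho_j\le\log\operatorname{tr}(H^{-1}H').$$

Apply these two facts and Lemma 4.3 to the $l_i$ successive steps. By (4.5), the form at the largest scale is uniformly equivalent to $\|\cdot\|^2$. For fixed $p$ and $\delta$, the number of scales that are not $\delta$-pinched is bounded independently of $i$. Dividing by $l_i$ and letting $i\to\infty$ gives
$$\log\mathcal Z\le n\log p+\bar{\mathcal N}+o_p(1).\tag{4.8}$$

*Step 2: the use of K-semistability.* Choose orthonormal bases $\mathbf e_q$ of $E_{p,q}$ that are also $H_{\tau_i}$-orthogonal. By (2.3), $\nu_{\tau_i}(\Phi^{-1}U)\to1$ for every neighbourhood $U$ of $0$. Lemma 4.2(a), (4.3) and (4.4) give
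$$\frac1p\sum_qb_q\log\det\big(H_{\tau_i}|_{E_{p,q}}\big)\ge-A-\frac{nS_i-A}{\gamma_p}-C_p\ge-\frac{nS_i}{\gamma_p}-C_p' .$$
Each determinant is at most the product of the $\dim E_{p,q}$ largest eigenvalues of $H_{\tau_i}$ on $E$. Hence $\sum_jc_j\lambda_j\le n+o_p(1)$. Together with (4.1) and (4.8), this gives
$$0\le\sum_jc_j\log\frac{c_j}{\varrho_j}=\sum_jc_j\log c_j+\sum_jc_j\lambda_j+\log\mathcal Z\le\bar{\mathcal N}-\mathcal N_*+o_p(1).$$
Letting $p\to\infty$ proves $\bar{\mathcal N}=\mathcal N_*$. By Pinsker's inequality we also get, for any choice of $E$,
$$\sum_j|c_j-\varrho_j|=o_p(1).\tag{4.9}$$

*Step 3: the volume form.* Suppose that $\dot\varphi(x_i,t_i)\ge-(m-3\kappa)S_i$ along a subsequence, where $0<3\kappa<m$. Since $\Box\dot\varphi\le C$ and $\dot\varphi\le C$, at the scale $\tau_i$ we have
$$A\le(m-3\kappa+o(1))S_i\qquad(i\to\infty).$$

Fix $r$ such that $-rK_F$ is base point free. Take $p$ and $p'$ divisible by $r$, with $p'/p=\kappa\alpha/n+o_p(1)$. Choose $E$ to contain also all products $\sigma_0^{(p-p')/r}\sigma'$, with $\sigma_0\in L_r$ and $\sigma'\in E_{p',p'}$.

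Take $U$ so small that $L_r$ has no base points over $\bar U$ and Lemma 4.2(b) holds for $p'$. Averaging over the unit sphere of $L_r$ gives, for each $i$, a unit vector $\sigma_0$ with $\int\log|\sigma_0|^2_\Omega\,d\mu\ge-C$. By (4.4), every unit vector $\sigma'\in E_{p',p'}$ satisfies
$$\int\log|\sigma'|_\Omega^2\,d\mu\ge-\frac{p'n}{\alpha}S_i-C_p .$$
So (4.3) gives, for large $p$ and then large $i$,
$$\log H_{\tau_i}\big(\sigma_0^{(p-p')/r}\sigma'\big)\ge-p\,(m-\tfrac32\kappa)S_i .$$
These products have norm at most $C_p$. By the min–max principle, at least $\dim E_{p',p'}\ge c_\kappa p^n$ of the $\lambda_j$ are at most $m-\kappa$, where $c_\kappa>0$ does not depend on $p$.

For these $j$, (4.8) and (4.1) give
$$\varrho_j\ge\frac{e^\kappa-o_p(1)}{Vp^n},\qquad c_j\le\frac{1+o_p(1)}{Vp^n}.$$
This contradicts (4.9) for large $p$. ∎

## 5. Estimates at the parabolic scale

Let $O\subset Y^\circ$ be open, and let $t\ge\frac12$. Write $u\lesssim\tau^a$ if, for every $\varepsilon>0$, a bound $|u|\le C\tau^{a-\varepsilon}$ holds on each compact subset of the domain of $u$. By Proposition 4.1 and compactness, the condition
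$$\omega^n/\Omega\lesssim\tau^m\quad\text{over }O\tag{5.1}$$
holds for $O=Y^{ss}$.

We use local holomorphic coordinates $(z,w)$ on $X$, where $z$ is pulled back from the base. The symbols $\partial_z$ and $\partial_w$ stand for arbitrary real coordinate derivatives. Define
$$\mathcal A=\{u:(\sqrt\tau\,\partial_z)^\alpha\partial_w^\beta u\lesssim1\ \text{ for all multi-indices }\alpha,\beta\}.$$
This is an algebra, and it does not depend on the choice of coordinates. We will use the following fact:
$$u\in\tau^{-K}\mathcal A\ \text{ for some }K\quad\text{and}\quad u\lesssim1\qquad\Longrightarrow\qquad u\in\mathcal A.\tag{5.2}$$
It follows by interpolating between $C^0$ and $C^N$, with $N$ arbitrarily large, in the coordinates $(z/\sqrt\tau,w)$.

Let $G$ be the matrix of $\omega$ in the frame $(\partial/\partial z_a,\ \tau^{-1/2}\partial/\partial w_b)$. Let $\underline\varphi$ be the fibre average of $\varphi$ with respect to $\omega_0^m$, and put $\psi=(\varphi-\underline\varphi)/\tau$.

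**Proposition 5.1.** *Assume (5.1). Then $\psi=o(|\log\tau|)$ locally uniformly over $O$, and the entries of $G$ and $G^{-1}$ belong to $\mathcal A$.*

*Proof.* **The potential.** On a fibre, $\omega=\tau(\omega_0+dd^c\psi)$. By (2.2), $\omega^m\wedge\omega_Y^k\le C\omega^n$. So on the fibres over a compact set,
$$(\omega_0+dd^c\psi)^m\le K\omega_0^m,\qquad K=C_\varepsilon\tau^{-\varepsilon}.$$
Put $\psi'=\psi-\sup\psi$ on such a fibre. Skoda's estimate gives $\int e^{-2a\psi'}\omega_0^m\le C$, with $a>0$ and $C$ uniform in this compact smooth family. Solve
$$(\omega_0+dd^ch)^m=c\,e^{-a\psi'}\omega_0^m,\qquad \sup h=0,$$
where necessarily $C^{-1}\le c\le1$. Kołodziej's estimate [K] gives $h\ge-C$.

At a minimum point of $\psi'-h$ we have $ce^{-a\psi'}\le K$. It follows that $\psi'\ge-a^{-1}\log K-C$ everywhere. Since $\varepsilon$ is arbitrary, the first claim follows.

**The metric.** We follow Tosatti's use of the fibre average [To]. Take $\bar B_4\subset O$, and put $u=\operatorname{tr}_\omega(\tau\omega_0)$. The Schwarz lemma calculation gives $\tau\Box\log u\le C_0u$. We also have
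$$\tau\Box\psi=\psi+\dot\varphi-\partial_t\underline\varphi-n+\operatorname{tr}_\omega(\hat\omega+dd^c\underline\varphi).$$
The terms on the right are estimated as follows.

- Integrating $dd^c\varphi\ge-\hat\omega$ over the fibres gives $dd^c\underline\varphi\ge-C\omega_Y$. So the last term is at least $u-C$.
- Since $\hat\omega^n\ge C^{-1}\tau^m\Omega$, the arithmetic–geometric mean inequality gives $\dot\varphi\ge m\log\tau-n\log(u+C)-C$.
- By (2.2), $\partial_t\underline\varphi\le C$.

Hence $\tau\Box\psi\ge\frac12u-C|\log\tau|$. Consider
$$Q=\log(\chi^2u)-(2C_0+2)\psi .$$
At a spacetime maximum of $Q$ with $t>\frac12$, we get $u\le C|\log\tau|+C\chi^{-2}$. Since $\psi=o(|\log\tau|)$, it follows that $\chi^2u\lesssim1$. Thus $\operatorname{tr}_\omega\hat\omega\lesssim1$. By (5.1), also $\operatorname{tr}_{\hat\omega}\omega\lesssim1$.

**Higher derivatives.** Fix $(z_0,t_0)$. In the variables $\big((z-z_0)/\sqrt{\tau_0},\ w,\ (t-t_0)/\tau_0\big)$, the metrics $\omega/\tau_0$ form a Kähler–Ricci flow on a parabolic cylinder of fixed size. They lie between $K^{-1}$ and $K$ times the Euclidean metric, where $K=C_\varepsilon\tau_0^{-\varepsilon}$.

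The interior estimates of Sherman–Weinkove [ShW, Theorem 1.1] bound the first derivatives of the metric, and each covariant derivative of its curvature, by a constant times a power of $K$. Elliptic estimates for $\Delta g_{i\bar j}=-R_{i\bar j}+g^{-1}*g^{-1}*\partial g*\partial g$, on balls whose radius is a negative power of $K$, then give polynomial bounds for every coordinate derivative. The powers do not depend on $\varepsilon$, which is arbitrary. ∎

In particular, under (5.1),
$$|\mathrm{Rm}|\lesssim\tau^{-1},\qquad |\nabla_{\partial_z}\partial_z|\lesssim\tau^{-1/2},\qquad |\nabla^ju|\lesssim\tau^{-j/2}\quad(u\in\mathcal A).\tag{5.3}$$

## 6. The linear estimate

Define
$$\mathcal B=\{u:\ u,\ \partial_zu,\ \partial_z^2u,\ \tau^{-1}\partial_wu\in\mathcal A\}.$$
Note that $\tau\mathcal A\subset\mathcal B$.

**Theorem 6.1.** *Let $O\subset Y^{ss}$ be open, and let $u$ be a smooth real function on $\Phi^{-1}O\times[\frac12,1)$. If $u\in\mathcal A$ and $\Box u\in\mathcal A$, then $u\in\mathcal B$.*

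*Proof.* **Step 1: localization.** Take any coordinate ball $\bar B_4\subset O$. Then $\Box(\chi u)\in\tau^{-1/2}\mathcal A$, so $|\nabla\Box(\chi u)|\lesssim\tau^{-1}$. By (2.1) and the maximum principle, $|\nabla(\chi u)|\lesssim1$.

Since the ball is arbitrary, $|\nabla u|\lesssim1$ over $O$. By (5.2), $\partial_zu$ and $\tau^{-1/2}\partial_wu$ belong to $\mathcal A$. Hence $\Box(\chi u)\in\mathcal A$. We now replace $u$ by $\chi u$, which is defined on all of $X$.

Fix $\varepsilon\in(0,\frac1{10})$ and a base point $(x_0,t_0)$ with $x_0\in X(1)$. Put $S=\log(1/\tau_0)$. Constants may depend on $u$ and $\varepsilon$, but not on the base point.

**Step 2: subtracting the linear modes.** By Proposition 5.1 and (2.3), for small $\theta$ we have
$$M_\theta(\ell)\ge c_{\varepsilon'}\theta^{\varepsilon'}|\ell|^2\ \text{ for every }\varepsilon'>0,\qquad \|\nabla(\chi\ell)\|_{2,\theta}^2=(1+o(1))M_\theta(\ell)\ \text{ as }\theta\to0.\tag{6.1}$$
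Let $s_0$ be a large constant. For $s\in[s_0,S]$ and $\theta=e^{-s}$, let $\ell_s$ minimize $\|\nabla(u-\chi\ell)\|_{2,\theta}$ among linear functions $\ell$. Set
$$v_s=u-\chi\ell_s,\qquad D(s)=\|\nabla v_s\|^2_{2,\theta}.$$
By (6.1) and Step 1, $|\ell_s|\le\theta^{-1}$. The function $\Box(\chi\ell_s)$ vanishes on $X(3)$. So (2.3) and (5.3) give
$$\|\nabla^j\Box v_s\|_{3,\theta'}\le C(\tau_0+\theta')^{-j/2-\varepsilon}\qquad(j=1,2,\quad 0<\theta'\le\theta).\tag{6.2}$$

Put $\eta=\varepsilon/100$. By minimality, the variation of $\ell_s$ does not contribute to $D'(s)$. Hence (2.1) and (6.2) give
$$D'(s)\le-\theta\|\nabla^2v_s\|_{2,\theta}^2+\eta D(s)+Ce^{-(1-2\varepsilon)s}.\tag{6.3}$$

Let $\delta$ be given by Lemma 3.4. Let $\mathcal G$ be the set of $s\in[s_0,S]$ such that $e^{-s}$ is $\delta$-good and $\mathcal N(e^{-s})\ge\mathcal N_*-\delta$. By compactness of $\bar B_1\subset Y^{ss}$, the first limit in Proposition 4.1 is uniform in $x_0$. Together with Lemma 3.1 and (6.1), this gives
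$$\big|[s_0,S]\setminus\mathcal G\big|\le\varepsilon S+C.\tag{6.4}$$

**Step 3: non-concentration.** Let $s\in\mathcal G$ with $s\ge s_0+1$. By (2.1), (H3) and (6.2),
$$\|\nabla v_{s-1}\|_{3,\theta}\le D(s-1)^{1/2}+C\theta^{1/2-\varepsilon}.$$
The same argument, with (6.1) and $M_{e\theta}\le2M_\theta$, gives for every linear $\ell$
$$\|\nabla(\chi\ell)\|_{3,\theta}\le\|\nabla(\chi\ell)\|_{2,e\theta}+C\theta|\ell|\le2\|\nabla(\chi\ell)\|_{2,\theta}.$$
Take $\ell=\ell_s-\ell_{s-1}$. Then $\nabla(\chi\ell)$ is an orthogonal projection of $\nabla v_{s-1}$ in $L^2(\nu_\theta)$. Hence $\|\nabla v_s\|_{3,\theta}\le3\|\nabla v_{s-1}\|_{3,\theta}$, and so
$$\|\nabla v_s\|^2_{3,\theta}\le18D(s-1)+Ce^{-(1-2\varepsilon)s}.$$

**Step 4: decay.** For $s\in\mathcal G$, Lemma 3.4 applies to $Z=\nabla v_s$. So for $s\ge s_0+1$, (6.3) gives
$$D'(s)\le Ce^{-(1-2\varepsilon)s}+\begin{cases}-(1-\eta)D(s)+18\eta D(s-1),&s\in\mathcal G,\\ \eta D(s),&s\notin\mathcal G.\end{cases}$$
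Let $\lambda(s)=1-3\varepsilon$ on $\mathcal G$ and $\lambda(s)=-1$ elsewhere, and put $\bar D(s)=K\exp(-\int_{s_0}^s\lambda)$. Then
$$\bar D(s-1)\le e\bar D(s),\qquad \bar D(s)\ge Ke^{-(1-3\varepsilon)s},\qquad (1+18e)\eta<\varepsilon .$$
For large $K$, the function $\bar D$ is therefore a supersolution of this differential inequality, and $D\le\bar D$ on $[s_0,s_0+1]$. Gronwall's inequality on successive unit intervals gives $D\le\bar D$ on $[s_0,S]$. By (6.4),
$$D(S)\le C\tau_0^{1-5\varepsilon}.$$

**Step 5: pointwise bounds.** Let $v=v_S$. Integrating (2.1) over $0<\theta\le\tau_0$ and using (6.2) gives
$$|\nabla v|^2(x_0,t_0)+\int_0^{\tau_0}\|\nabla^2v\|_{2,\theta}^2\,d\theta\le C\tau_0^{1-5\varepsilon}.$$
So there is $\theta\le\tau_0^{1+\varepsilon}$ with $\|\nabla^2v\|^2_{2,\theta}\le C\tau_0^{-6\varepsilon}$.

The Hessian of $v$ solves the Lichnerowicz heat equation with source $\nabla^2\Box v$, and it is supported in $X(4)$. By (5.3), on $[t_0-\tau_0,t_0]$,
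$$\Box|\nabla^2v|^2\le C\tau_0^{-1-\varepsilon}|\nabla^2v|^2+\tau_0^{1+\varepsilon}|\nabla^2\Box v|^2 .$$
Gronwall's inequality and (6.2) now give $|\nabla^2v|^2(x_0,t_0)\le C\tau_0^{-6\varepsilon}$.

Near $x_0$, the difference $u-v$ is linear in $z$. Hence
$$\partial_wu=\partial_wv,\qquad \partial_z^2u=\nabla^2v(\partial_z,\partial_z)+(\nabla_{\partial_z}\partial_z)v .$$
The base point and $\varepsilon$ are arbitrary. So Proposition 5.1 and (5.3) give $\partial_wu\lesssim\tau$ and $\partial_z^2u\lesssim1$. By (5.2), $u\in\mathcal B$. ∎

## 7. Smooth convergence

We prove (1.1), which gives (a)$\Rightarrow$(b). The implication (b)$\Rightarrow$(c) is trivial.

Work over a coordinate ball in $Y^{ss}$. Let $\hat G$ and $\mathsf H(u)$ be the matrices of $\hat\omega$ and $dd^cu$ in the frame used to define $G$. Then
$$G=\hat G+\mathsf H(\varphi),\qquad \Delta u=\operatorname{tr}(G^{-1}\mathsf H(u)),\qquad \dot\varphi=m\log\tau+\log\det G+h,\tag{7.1}$$
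where $h$ is smooth and independent of time. All coordinate derivatives of $\hat G$ are bounded. If $u\in\mathcal B$, then the entries of $\mathsf H(u)$ lie in $\mathcal A$.

**Claim.** *For every multi-index $\alpha$, in every chart $(z,w)$, we have $\partial_z^\alpha\varphi\in\mathcal B$ and $\partial_z^\alpha\dot\varphi\in\mathcal A$.*

By Proposition 5.1 and (7.1), $\dot\varphi\in\mathcal A$. Integrating in time gives $\varphi\in\mathcal A$. Also $\Box\varphi=\dot\varphi-n+\operatorname{tr}_\omega\hat\omega\in\mathcal A$. Theorem 6.1 gives $\varphi\in\mathcal B$, which proves the claim for $\alpha=0$.

Assume the claim up to order $j$, and let $|\alpha|=j+1$. Then $\partial_z^\beta G\in\mathcal A$ for $|\beta|\le j$. Apply $\partial_z^\alpha$ to the last equation in (7.1). Every term on the right lies in $\mathcal A$, except possibly $\operatorname{tr}(G^{-1}\mathsf H(\partial_z^\alpha\varphi))$. Thus
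$$\partial_z^\alpha\varphi\in\mathcal A,\qquad \Box\,\partial_z^\alpha\varphi\in\mathcal A .$$

To apply Theorem 6.1 we need a function defined on whole fibres. Choose smooth time-independent lifts $\xi_1,\dots,\xi_{2k}$ of the real coordinate fields of the base, and put $u=\xi_1^{\alpha_1}\cdots\xi_{2k}^{\alpha_{2k}}\varphi$. In a chart,
$$u-\partial_z^\alpha\varphi=\sum_{|\beta|\le j,\ |\gamma|\ge1}a_{\beta\gamma}(z,w)\,\partial_w^\gamma\partial_z^\beta\varphi ,$$
a finite sum with smooth coefficients. By the induction hypothesis, this difference lies in $\tau\mathcal A\subset\mathcal B$, and its time derivative lies in $\mathcal A$. Hence $u\in\mathcal A$ and $\Box u\in\mathcal A$.

Theorem 6.1 gives $u\in\mathcal B$, and so $\partial_z^\alpha\varphi\in\mathcal B$. By (7.1), $\partial_z^\alpha\dot\varphi\in\mathcal A$. This proves the claim.

In particular $\partial_z^\alpha\partial_w^\beta\dot\varphi\lesssim1$ for all $\alpha,\beta$. Integrating in time, $\varphi(t)$ converges to a smooth function $\varphi_T$, at the rate $\tau^{1-\varepsilon}$ in every $C^N$ norm. Since $\partial_w\varphi\lesssim\tau$, the limit is a function on the base. The form $\omega_T=\omega_Y+dd^c\varphi_T$ is positive by (2.2). This proves (1.1). ∎

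*Proof of Corollary 1.2.* Projective spaces are K-semistable, so only the Gromov–Hausdorff statement needs proof. By (1.1), the off-diagonal blocks of $G$ are $\lesssim\tau^{1/2}$. By Proposition 5.1, the inverse of its fibre block is $\lesssim1$. So the Schur complement of the fibre block tends to $\omega_T$, and
$$(1-o(1))\,\Phi^*\omega_T\le\omega(t)\le\Phi^*\omega_T+o(1)\,\omega_0 .$$
Projecting and lifting curves shows that $\Phi$ is an $o(1)$-isometry onto $(Y,\omega_T)$. ∎

## 8. Smooth bounds imply K-semistability

It remains to prove (c)$\Rightarrow$(a). Suppose that (c) holds over a ball $O$ containing $y$.

By (2.2) and elliptic regularity, $\varphi$ is locally bounded in every $C^N$ over $O$. On each fibre, $\psi$ is $\omega_0$-plurisubharmonic with mean zero, so its $L^1$ norm is bounded. Thus $\varphi-\underline\varphi=\tau\psi$ is $O(\tau)$ in $L^1$ and bounded in every $C^N$. By interpolation, all coordinate derivatives of $\psi$ are $\lesssim1$.

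Write
$$\omega=(t\omega_Y+dd^c\underline\varphi)+\tau(\omega_0+dd^c\psi).$$
Hadamard's inequality gives (5.1), so Proposition 5.1 applies. The first summand is pulled back from the base, and by (2.2) it is uniformly positive there for small $\tau$. The off-diagonal blocks of $G$ are $\lesssim\tau^{1/2}$.

Let $F=X_y$ and $\Omega_F=(\Omega/\omega_Y^k)|_F$, so that $\operatorname{Ric}(\Omega_F)=\omega_0|_F$. Computing $\det G$ by the Schur complement, we get on $F$
$$\dot\varphi=\log\frac{(\omega_0+dd^c\psi)^m}{\Omega_F}+c(t)+O(\tau^{1/2}).$$

Let $\mathrm{MA}_\psi$ and $\mu_\psi$ be the probability measures on $F$ proportional to $(\omega_0+dd^c\psi)^m$ and $e^{-\psi}\Omega_F$. Put $s=\log(1/\tau)$. Since $\partial_s\psi=\psi+\dot\varphi-\partial_t\underline\varphi$, we have
$$\partial_s\psi=\log\frac{\mathrm{MA}_\psi}{\mu_\psi}+\tilde c(s)+O(e^{-s/2}).$$

Consider the Ding functional $\mathcal D(\psi)=-\mathcal E(\psi)-\log\int_Fe^{-\psi}\Omega_F$, where $\mathcal E$ is the primitive of $\mathrm{MA}$ with $\mathcal E(0)=0$. By Pinsker's inequality,
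$$\frac d{ds}\mathcal D(\psi)=\int_F\partial_s\psi\,(\mu_\psi-\mathrm{MA}_\psi)\le-\|\mu_\psi-\mathrm{MA}_\psi\|_{L^1}^2+Ce^{-s/2}.$$
On the other hand, $|\mathcal D(\psi)|\le\operatorname{osc}_F\psi+C=o(s)$ by Proposition 5.1. So for every $\varepsilon>0$ there is a time at which $\|\mu_\psi-\mathrm{MA}_\psi\|_{L^1}\le\varepsilon$.

The Ding functional is convex along weak geodesics [Bt]. The geodesic from this $\psi$ to a Kähler potential $\psi'$ has pointwise speed at most $\sup|\psi'-\psi|$. Therefore
$$\mathcal D(\psi')\ge\mathcal D(\psi)-\varepsilon\sup|\psi'-\psi|\ge-\varepsilon\sup|\psi'|-C_\varepsilon .\tag{8.1}$$
By decreasing approximation, (8.1) holds for every bounded $\omega_0$-plurisubharmonic $\psi'$.

By Berman [Be], each normal test configuration for $(F,-K_F)$ determines a geodesic ray $\psi_r$ with $\sup|\psi_r|\le Cr$. Its Donaldson–Futaki invariant is at least a positive multiple of $\lim_{r\to\infty}\mathcal D(\psi_r)/r$. Since $\varepsilon$ in (8.1) is arbitrary, this limit is nonnegative. Hence $F$ is K-semistable, and Theorem 1.1 is proved. ∎
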